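\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\qedsymbol}{\textbf{Q.E.D.}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\lap}{\partial\bar\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\jz}{\langle\zeta\rangle}
\newcommand{\one}{\mathbf 1}

\title{Orthogonal polynomials in the complex plane at singularities of lemniscate type: universality for general potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
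\begin{document}
\maketitle

\begin{abstract}
We determine the critical asymptotics of polynomials orthogonal with respect to
$$|z|^{2c}e^{-NQ(z)}dA(z)$$
when the eigenvalue support of the associated normal matrix model has a zero of $\Delta Q$ on its boundary. This regime has been understood for the potential $|z|^{2s}-t(z^s+\bar z^s)$, where it is governed by Painlev\'e IV. We treat general potentials.

At every point where the support has positive area density, we show that the scaling limit of the correlation kernel is determined by the leading Taylor term of $\Delta Q$ and the local shape of the support. At singularities of lemniscate type we also obtain the double scaling limit, the strong asymptotics of the polynomials up to and including the singular point, and a universal term in the variation of the partition function across the transition. The Painlev\'e IV kernel is universal for symmetric singularities. It belongs to a continuous family of distinct kernels which already occur for polynomial potentials.

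The proofs use weighted $\db$-estimates and a duality argument in place of a Riemann--Hilbert problem.
\end{abstract}
\tableofcontents

\section{Introduction}
We study planar orthogonal polynomials at a phase transition of the normal matrix model. Let $Q\in C^2(\C)$ be real valued, with $Q(z)/\log|z|\to+\infty$ at infinity. Let $c>-1$, let $N$ be a positive integer, and put $dA=dx\,dy/\pi$. The monic polynomials $p_n$ of degree $n$ are defined by
\begin{equation}
\int_\C p_n\overline{p_l}\,W_N\,dA=h_{n,N}\delta_{nl},\qquad W_N(z)=|z|^{2c}e^{-NQ(z)}.
\end{equation}
The eigenvalues of an $n\times n$ random normal matrix with weight $W_N$ form a determinantal process. Its kernel with respect to $W_NdA$ and its partition function (divided by $n!$) are
\[
K_{n,N}(z,z')=\sum_{l<n}\frac{p_l(z)\overline{p_l(z')}}{h_{l,N}},\qquad Z_{n,N}=\prod_{l<n}h_{l,N}.
\]
When $n/N\to1$ the eigenvalues are distributed according to the equilibrium measure $d\mu=\rho\one_S\,dA$, where $\rho=\lap Q$ and $S=\operatorname{supp}\mu$ is the \emph{droplet} \cite{HM}. This probability measure is characterized by the existence of a constant $\ell$ such that
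\begin{equation}\label{EL}
u(z):=Q(z)-\int\log|z-z'|^2d\mu(z')-\ell\ \ge0\ \text{ on }\C,\qquad u=0\ \text{ on }S.
\end{equation}

At interior points of $S$ where $\rho>0$, the rescaled kernel tends to the Ginibre kernel \cite{AHM,Ber}. Interior zeros of $\rho$ and interior point charges were treated in \cite{AS,AKS}. For real analytic $Q$ and a smooth Jordan boundary on which $\rho>0$, Hedenmalm and Wennman \cite{HW} found a full expansion of $p_n$ and deduced that the error function kernel is universal at the edge. Cronvall and Wennman \cite{CW} extended edge universality to regular droplets with several components and to hard edges. Cusps and double points, at which $\rho>0$, were considered in \cite{AKMW} and, for an explicit potential, in \cite{BBLM,KLY,BSY}.

A different transition takes place when the boundary passes through a zero of $\rho$. The model case is
\begin{equation}\label{model}
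Q(z)=|z|^{2s}-t(z^s+\bar z^s).
\end{equation}
At $|t|=s^{-1/2}$ its droplet is bounded by a lemniscate whose $s$ petals meet at the origin. Balogh, Grava and Merzi \cite{BGM} obtained the strong asymptotics of $p_n$ on either side of this value. They pointed to two further problems: the critical regime, where they expected Painlev\'e IV, and the partition function. Painlev\'e IV asymptotics for \eqref{model} were then established by Bertola, Elias Rebelo and Grava \cite{BEG} for the polynomials, and by Byun, Lee and Yang \cite{BLY} for the kernel. The partition function was studied by Dea\~no and Simm \cite{DS}.

These works use the symmetry of \eqref{model} to pass to a Gaussian weight with one point charge. A general perturbation of $Q$ destroys this reduction, and the description of the scaling limits at singular boundary points for general potentials is stated as open in \cite{BLY}. For general potentials even a point charge at a regular edge point lies outside the range of the Fisher--Hartwig asymptotics of \cite{BDHK}. In this work we treat the transition without symmetry or exact solvability.

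\subsection{Statement of results}
We place the point of interest at the origin and assume that
\begin{equation}\label{taylor}
Q=2\Re P+Q_0+o(|z|^d),\qquad \rho=\lap Q_0+o(|z|^{d-2}),\qquad z\to0.
\end{equation}
Here $P$ is a holomorphic polynomial, and $Q_0$ is a real homogeneous polynomial of degree $d\ge2$ which is not harmonic. This holds with $d=2$ whenever $\rho(0)>0$. It holds with some $d$ whenever $Q$ is real analytic and not harmonic near $0$. Put
\[
r=N^{-1/d},\qquad u_N(\zeta)=Nu(r\zeta),\qquad W(\zeta)=|\zeta|^{2c}e^{-Q_0(\zeta)},
\]
\[
\mathbf K_{n,N}(\zeta,\eta)=r^{2+2c}e^{-NP(r\zeta)-N\overline{P(r\eta)}}K_{n,N}(r\zeta,r\eta).
\]
For a continuous function $U$, let $\cE(U)$ be the space of entire functions $f$ such that
\[
|f(\zeta)|^2\le C(1+|\zeta|)^Ce^{Q_0(\zeta)-U(\zeta)}\quad\text{for some }C=C(f),
\]
and let $\cH(U)=\cE(U)\cap L^2(WdA)$.

\begin{theorem}[Universality]\label{T1}
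Assume \eqref{taylor} and
\[
\liminf_{\varepsilon\to0}\varepsilon^{-2}A(S\cap\{|z|<\varepsilon\})>0,
\]
and let $n-N$ be bounded. The sequence $(u_N)$ is precompact in $C^1_{\rm loc}(\C)$. Along any subsequence with $u_N\to u_0$, the kernel $\mathbf K_{n,N}$ converges locally uniformly to the reproducing kernel of $\cH(u_0)$, which is a closed subspace of $L^2(WdA)$.

If $S$ has a tangent cone $\Sigma$, in the sense that $\one_{S/\varepsilon}\to\one_\Sigma$ in $L^1_{\rm loc}$, then no subsequence is needed. In that case $u_0$ is the unique $C^1$ function with
\begin{equation}\label{u0}
\lap u_0=\one_{\C\setminus\Sigma}\,\lap Q_0,\qquad u_0=0\ \text{ a.e. on }\Sigma.
\end{equation}
\end{theorem}

\begin{remark}
Nothing is assumed about the droplet away from the origin. Let $\cN$ denote the standard normal distribution function. For $c=0$, $Q_0=|\zeta|^2$ and $\Sigma=\{\Re\zeta\le0\}$, comparison with the Ginibre ensemble shows that the limit is $e^{\zeta\bar\eta}\cN(-\zeta-\bar\eta)$. Thus edge universality holds for $C^2$ potentials at any point where $\rho>0$ and $S$ has a tangent half-plane.
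\end{remark}

The polynomials themselves depend on the whole outer boundary. Let $\Omega$ be the unbounded component of $\C\setminus S$, and let $\Gamma=\partial\Omega$.

\begin{definition}\label{def}
Let $s,m$ be positive integers. We say that $Q$ has a \emph{singularity of lemniscate type} at the origin if the following hold for some $\sigma>0$.
\begin{itemize}
\item $S$ is connected, $u>0$ in $\Omega$, and $Q$ is real analytic near $\Gamma$.
\item Near each point of $\Gamma\setminus\{0\}$ we have $\rho>0$, and $\Gamma$ is a $C^{1,\sigma}$ arc with $\Omega$ on one side and $S$ on the other.
\item \eqref{taylor} holds with $Q_0=|z|^{2s}$. Near $0$ the complement of $S$ consists of $m$ curvilinear sectors of opening $\pi/s$, all contained in $\Omega$. They are bounded by $2m$ arcs of class $C^{1,\sigma}$ which leave $0$ in distinct directions.
\end{itemize}
We denote the directions of the bisectors by $\alpha_1,\dots,\alpha_m$, and put
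\[
w_j(\zeta)=(e^{-i\alpha_j}\zeta)^s,\qquad \Delta_j=\{|\arg(e^{-i\alpha_j}\zeta)|<\pi/2s\}.
\]
\end{definition}

The opening $\pi/s$ is the smallest one compatible with \eqref{u0}. The case $s=m=1$ is a point charge at a regular edge point. The model \eqref{model} has $m=s$ equally spaced sectors, but this configuration is not forced.

\begin{proposition}\label{flowers}
Let the closed sectors $\overline{\Delta}_1,\dots,\overline{\Delta}_m$ meet only at $0$. There is a polynomial $P$ of degree $m<2s$ such that $|z|^{2s}+2\Re P$ has a singularity of lemniscate type with these sectors.
\end{proposition}

\noindent{\bf Uniform asymptotics.}
Let $\Phi$ map $\Omega$ conformally onto $\{|\xi|>1\}$, with $\Phi(\infty)=\infty$ and $\Phi'(\infty)>0$. On $\Gamma\setminus\{0\}$ put $b=|\Phi'|/\sqrt\rho$. As $z\to0$ in the $j$-th sector, $\Phi$ tends to a point $\xi_j$ of the unit circle and $b$ tends to a number $b_j>0$ (Section~\ref{geom}).

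Put $\tau_n=(n-N)/\sqrt N$. Let $\mathcal Q$ be the bounded holomorphic function in $\Omega$, and $D$ the outer function in $\Omega$, such that $\mathcal Q(\infty)\in\mathbb R$, $D(\infty)>0$ and
\[
\Re\mathcal Q=Q,\qquad |D|^2=\rho\,b\,|z|^{-2c}e^{-\tau_n^2b^2/2}\qquad\text{on }\Gamma\setminus\{0\}.
\]
The outer approximation and its leading coefficient are
\begin{equation}
q_n=\Big(\frac N{2\pi}\Big)^{1/4}D\,\Phi^ne^{N\mathcal Q/2},\qquad \kappa_n=\lim_{z\to\infty}z^{-n}q_n(z).
\end{equation}
Its phases at the singular point are recorded by
\begin{equation}\label{gamma}
\gamma_j=\gamma_j(n,N)=\sqrt{b_j}\ \lim_{x\downarrow0}\frac{q_ne^{-NP}}{|q_ne^{-NP}|}(xe^{i\alpha_j}).
\end{equation}

The local approximation depends on $m$ real times $\mathbf t=(t_1,\dots,t_m)$. Let $u_{\mathbf t}=2(\Re w_j)^2-2t_j\Re w_j$ in $\Delta_j$, and $u_{\mathbf t}=0$ outside the sectors. Put
\[
e_j(\zeta)=s(2\pi)^{-1/4}(e^{-i\alpha_j}\zeta)^{s-1-c}\exp\big(-\tfrac12w_j^2+t_jw_j-\tfrac14t_j^2\big).
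\]
Let $\chi_*$ be a smooth radial cut-off, equal to $0$ for $|\zeta|\le1$ and to $1$ for $|\zeta|\ge2$. Let $\chi_j$ be the product of $\chi_*$ with a smooth cut-off in $\arg\zeta$, which equals $1$ on a sector slightly wider than $\Delta_j$ and vanishes outside a sector slightly wider still. We define $\Psi_j$ by the conditions
\begin{equation}\label{Psi}
\begin{gathered}
\Psi_j\in\cE(u_{\mathbf t}),\qquad \Psi_j-\chi_je_j\in L^2(WdA),\\
\int\Psi_j\bar f\,WdA=0\quad\text{for all entire $f$ with }\zeta^af\in\cH(u_{\mathbf t}),
\end{gathered}
\end{equation}
the last one being required for all large integers $a$. These conditions involve only $s$, $c$, the directions and $\mathbf t$.

\begin{theorem}[Critical case]\label{T2}
Let $Q$ have a singularity of lemniscate type. Let $n,N\to\infty$ with $\tau_n\to\tau\in\mathbb R$, and put $\mathbf t=(\tau b_1,\dots,\tau b_m)$. Then \eqref{Psi} has a unique solution for each $j$, and the following hold.
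\begin{itemize}
\item[(1)] On compact subsets of $\Omega\cup\{\infty\}$,
\[
h_{n,N}^{-1/2}p_n(z)=q_n(z)\big(1+O(N^{-1/4})\big).
\]
\item[(2)] The function $q_n$ continues analytically across $\Gamma\setminus\{0\}$. For any fixed $C$ and any $L_N\to\infty$, uniformly for $|z|\ge L_Nr$ and $\operatorname{dist}(z,\Omega)\le CN^{-1/2}|z|^{1-s}$,
\[
h_{n,N}^{-1/2}p_n(z)=q_n(z)(1+o(1)).
\]
\item[(3)] At the singular point, locally uniformly for $\zeta\in\C$,
\[
N^{1/4}r^{1+c}e^{-NP(r\zeta)}\,h_{n,N}^{-1/2}p_n(r\zeta)=\sum_{j=1}^m\gamma_j\Psi_j(\zeta)+o(1).
\]
\item[(4)] $\mathbf K_{n,N}$ converges locally uniformly to the reproducing kernel of $\cH(u_{\mathbf t})$.
\end{itemize}
\end{theorem}

The oscillating numbers $\gamma_j$ take the place of the residue of $n$ modulo $s$ in \cite{BGM,BEG}. They enter the norming constants, but they average out in the partition function.

\begin{theorem}[Partition function]\label{T3}
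Under the assumptions of Theorem~\ref{T2},
\begin{equation}\label{hn}
\kappa_n^2h_{n,N}=1+\frac1{\sqrt N}\Big(\mathcal R(\tau)+\sum_{i,j}\gamma_i\bar\gamma_jM_{ij}(\mathbf t)+o(1)\Big).
\end{equation}
Here $\mathcal R$ is the odd polynomial of degree at most three given by \eqref{R}. The Hermitian matrix $M(\mathbf t)$, given by \eqref{M}, depends only on $s$, $c$, the directions and $\mathbf t$. Moreover, with the usual sign convention for the sum when $n<N$,
\begin{equation}\label{Z}
\log\frac{Z_{n,N}}{Z_{N,N}}=-2\sum_{l=N}^{n-1}\log\kappa_l+\int_0^\tau\mathcal R(x)\,dx+\int_0^1\sum_jt_jM_{jj}(x\mathbf t)\,dx+o(1).
\end{equation}
\end{theorem}

Write $K^{(c)}_t$ for the limit kernel when $s=m=1$ and $\alpha_1=0$. Taking $Q=|z+1|^2$ in Theorem~\ref{T2} shows that it is the edge kernel of \cite{BLY}, with their parameter $\mathcal S=-t$ and with $\zeta$ replaced by $-\zeta$. They express its diagonal through Painlev\'e IV whenever the model Riemann--Hilbert problem of \cite{BEG} is solvable.

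\begin{corollary}[Painlev\'e IV]\label{PIV}
Let $Q_0=|\zeta|^{2s}$ and let $S$ have the tangent cone $\{\Re\zeta^s\le0\}$. Then the limit in Theorem~\ref{T1} is the kernel of the model \eqref{model},
\begin{equation}\label{Ksym}
s\sum_{l=0}^{s-1}(\zeta\bar\eta)^lK_t^{(c_l)}(\zeta^s,\eta^s),\qquad c_l=\frac{c+l+1}s-1,
\end{equation}
with $t=0$. In Theorem~\ref{T2} the limit is \eqref{Ksym} with $t=\tau b_1$, provided that $b_1=\dots=b_s$. On the other hand, different configurations of sectors in Proposition~\ref{flowers} give different limiting one-point functions.
\end{corollary}

The proofs have two main steps. We first show that rapidly decaying functions are dense in $\cH(u_0)$ and can be approximated by polynomials. We then pair $q_n$ with an approximate solution of the dual extremal problem. The resulting squared error is $O(N^{-1/2})$, which is the mass that the orthonormal polynomial gives to a microscopic neighbourhood of the singular point. This is precise enough to identify the local limit.

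Several ingredients come from earlier work. Limit kernels were described through spaces of entire functions in \cite{Lub} on the line and in \cite{AKM,AKMW} in the plane. The closest antecedent of Theorem~\ref{T1} is \cite{CW}, where the space at a regular edge is identified by a growth bound and a construction of peak polynomials. The correction of cut-off functions by $\db$-estimates follows \cite{AHM,Ber,HW}. Our dual function is the leading term of Hedenmalm's ansatz \cite{Hed} for the $\db$-problem of Its and Takhtajan \cite{IT}.

The remaining sections are arranged as follows.
\begin{itemize}
\item In Section~\ref{spaces} we prove a convergence theorem for spaces of weighted polynomials and deduce Theorem~\ref{T1}.
\item In Section~\ref{crit} we prove Theorem~\ref{T2}, and in Section~\ref{norms} we prove Theorem~\ref{T3}.
\item In Section~\ref{last} we prove Proposition~\ref{flowers} and Corollary~\ref{PIV}.
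\end{itemize}
Points where $S$ has zero density, such as cusps, are excluded, and we do not describe $p_n$ deep inside $S$. Formula \eqref{Z} gives the variation of the partition function across the transition, not $Z_{N,N}$ itself. For asymmetric configurations we characterize the limits by \eqref{Psi} but do not derive differential equations for them.

\section{The associated spaces of entire functions}\label{spaces}
The letters $C$ and $\delta$ denote positive constants independent of $N$. We write $\jz=(1+|\zeta|^2)^{1/2}$, and $B(\zeta,\varepsilon)$ for an open disc.

\subsection{A convergence theorem}
For each $N$ in a sequence, suppose we are given $\varphi_N\in C^2(\C)$, a polynomial $P_N$, an integer $n$, and a continuous subharmonic function $\psi_N$ for which $S_N=\operatorname{supp}\lap\psi_N$ is compact. We assume that
\[
\cP_N=\{e^{-P_N}p:\ \deg p<n\}\subset L^2_N:=L^2(|\zeta|^{2c}e^{-\varphi_N}dA),
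\]
and denote by $\Pi_N$ the orthogonal projection onto $\cP_N$. We make four further assumptions.
\begin{itemize}
\item[(A1)] $\varphi_N\to\varphi$ and $\psi_N\to\psi$ locally uniformly, and $\psi_N\le\varphi_N+C$ on $\C$.
\item[(A2)] For each $N$ the function $\psi_N+2\Re P_N-n'\log|\zeta|^2$ is bounded near infinity, for some $n'$ with $|n'-n|\le C$.
\item[(A3)] If $\zeta\in S_N$, then $\varphi_N(\zeta)\le\psi_N(\zeta)+C$, and $\lap\varphi_N\le C\jz^C$ on $B(\zeta,1)$.
\item[(A4)] There is a measurable set $\Sigma'$ with $\limsup_{R\to\infty}R^{-2}A(\Sigma'\cap B(0,R))>0$ such that $\lap\psi\ge\delta\one_{\Sigma'}$, and $\varphi\le\psi+C$ on $\Sigma'$.
\end{itemize}
The index $N=\infty$ refers to $\varphi$ and $\psi$. Let $\cH$ consist of the entire functions in $L^2_\infty$ for which $|f|^2e^{-\psi}$ grows at most polynomially. Put
\[
\cA_a=\Big\{f\text{ entire}:\ \int|f|^2\jz^{2a}e^{-\psi}dA<\infty\Big\}.
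\]
We say that $F_N\to F$ \emph{strongly} if the convergence holds in $L^2_{\rm loc}(|\zeta|^{2c}dA)$ and
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\|F_N\one_{|\zeta|>R}\|_N=0.
\]
In this case $\langle F_N,G_N\rangle_N\to\langle F,G\rangle_\infty$ whenever $\|G_N\|_N$ is bounded and $G_N\to G$ in $L^2_{\rm loc}(|\zeta|^{2c}dA)$.

\begin{theorem}\label{abs}
Under (A1)--(A4) the following hold.
\begin{itemize}
\item[(i)] $\cH$ is closed, and $\cA_a$ is a dense subspace of $\cH$ for all large $a$. For some $a_0$, every $f\in\cH$ satisfies $|f|^2\le C\|f\|_\infty^2\jz^{2a_0}e^\psi$, where $\|\cdot\|_\infty$ is the norm of $L^2_\infty$.
\item[(ii)] The reproducing kernel of $\cP_N$ converges locally uniformly to that of $\cH$.
\item[(iii)] If $F_N\to F$ strongly, then $\Pi_NF_N\to\Pi F$ strongly, where $\Pi$ is the orthogonal projection onto $\cH$.
\end{itemize}
\end{theorem}

\subsection{Weighted $\db$-estimates}
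We use H\"ormander's theorem in the following form \cite{Hor,Dem}. Let $\tilde\psi$ be subharmonic on $\C$, with $\lap\tilde\psi\ge\Lambda$ for a measurable function $\Lambda\ge0$. Then $\db v=F$ has a solution with
\begin{equation}\label{Hor}
\int|v|^2e^{-\tilde\psi}dA\le\int|F|^2\Lambda^{-1}e^{-\tilde\psi}dA
\end{equation}
whenever the right-hand side is finite (with $0/0=0$).

We also use a mean value inequality. If $f$ is holomorphic and $\lap\tilde\varphi\le\varepsilon^{-2}$ on $B(\zeta,\varepsilon)$, then $|f|^2\exp(-\tilde\varphi+|\cdot-\zeta|^2/\varepsilon^2)$ is subharmonic there. Hence
\begin{equation}\label{mean}
|f(\zeta)|^2e^{-\tilde\varphi(\zeta)}\le e\,\varepsilon^{-2}\int_{B(\zeta,\varepsilon)}|f|^2e^{-\tilde\varphi}dA.
\end{equation}

The next lemma gains polynomial decay by removing a bounded amount of mass from the droplet.

\begin{lemma}\label{borrow}
Fix $a>0$, and let $N$ be large or $N=\infty$. There is a function $U_{N,a}$, harmonic outside $S_N$ and outside a disc depending only on $a$, such that $\psi_N-U_{N,a}$ is subharmonic and $|U_{N,a}-a\log\jz^2|\le C_a$. Moreover, $\db v=F$ has a solution with
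\begin{equation}\label{dbar}
\int|v|^2\jz^{2a}e^{-\psi_N}dA\le C_a\int|F|^2\jz^{2a+4}e^{-\psi_N}dA
\end{equation}
whenever the right-hand side is finite.
\end{lemma}
\begin{proof}
The measures $\nu_N=\lap\psi_N\,dA$ converge vaguely to $\nu_\infty$, which has infinite mass by (A4). So there is a disc $B=B(0,R)$ with $\nu_N(B)>a$ for large $N$. Put
\[
U_{N,a}(\zeta)=\frac a{\nu_N(B)}\int_B\log|\zeta-\eta|^2d\nu_N(\eta).
\]
Only the lower bound for $|\zeta|\le2R$ needs an argument. By Jensen's formula,
\[
\int_{B(\zeta,4R)}\log\frac{(4R)^2}{|\zeta-\eta|^2}\,d\nu_N(\eta)
\]
equals the mean of $\psi_N-\psi_N(\zeta)$ over $\partial B(\zeta,4R)$. This is bounded by (A1), which gives the lower bound.

To obtain \eqref{dbar}, apply \eqref{Hor} with $\tilde\psi=\psi_N-U_{N,a+1}+\log\jz^2$ and $\Lambda=\jz^{-4}$.
\end{proof}

\subsection{Proof of Theorem~\ref{abs}}
\noindent{\bf Growth of polynomials.}
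We claim that, for some $a_0$,
\begin{equation}\label{growth}
|f(\zeta)|^2\le C\|f\|_N^2\jz^{2a_0}e^{\psi_N(\zeta)},\qquad f\in\cP_N,\ \zeta\in\C.
\end{equation}
For $|\zeta|\le2$ this follows from Cauchy's formula and (A1). For the other points of $S_N$ it follows from \eqref{mean} and (A3). Off $S_N$ the function $\log|f|^2-\psi_N-U_{N,a_0}$ is subharmonic. By (A2) it tends to $-\infty$ at infinity if $a_0$ is large. The maximum principle gives \eqref{growth}.

Consequently, any sequence $f_N\in\cP_N$ with bounded norms has a locally uniformly convergent subsequence. By \eqref{growth} and Fatou's lemma, the limit lies in $\cH$.

\medskip\noindent{\bf Approximation by polynomials.}
Let $a$ be large, in particular $a>c$, and let $f\in\cA_{a+1}$. Choose $R_N\to\infty$ so slowly that $|\psi_N-\psi|\le1$ on $B(0,2R_N)$. Put $\eta_N=1-\chi_*(\cdot/R_N)$. By \eqref{dbar} we can solve $\db v_N=f\db\eta_N$ with
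\[
\int|v_N|^2\jz^{2a}e^{-\psi_N}dA\le C\int_{|\zeta|>R_N}|f|^2\jz^{2a+2}e^{-\psi}dA\longrightarrow0.
\]
The entire functions $f_N=\eta_Nf-v_N$ converge locally uniformly to $f$, and $\int|f_N|^2\jz^{2a}e^{-\psi_N}dA$ is bounded. By (A2) and Liouville's theorem, $f_N\in\cP_N$. Since $a>c$ and $\psi_N\le\varphi_N+C$, we have $f_N\to f$ strongly.

\medskip\noindent{\bf Density.}
Let $f\in\cH$ and $a>0$. After decreasing $\delta$, (A4) provides arbitrarily large $R$ for which
\[
E=\Sigma'\cap\{\delta R<|\zeta|<R\}\quad\text{satisfies}\quad A(E)\ge\delta R^2.
\]
For such $R$ define
\[
y(\zeta)=\frac1{A(E)}\int_E\frac{\eta\,dA(\eta)}{\eta-\zeta},\qquad
T(\zeta)=\frac{a+1}{A(E)}\int_E\log\frac{|\zeta-\eta|^2}{R^2}\,dA(\eta).
\]
Uniformly in $R$ we have
\[
|y|\le\frac C{1+|\zeta|/R},\qquad |\db y|\le\frac CR\one_E,\qquad T=(a+1)\log\Big(1+\frac{|\zeta|^2}{R^2}\Big)+O(1).
\]
Also $y\to1$ pointwise as $R\to\infty$. Choose an integer $k$ so large that $y^kf$ is square integrable against $\jz^{2a}e^{-\psi}$. Put
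\[
\tilde\psi=\psi-U_{\infty,c+1}+\log\jz^2-T.
\]
We have $\lap T=O(R^{-2})\one_E$, and $U_{\infty,c+1}$ is harmonic near $E$ for large $R$. Hence $\lap\tilde\psi\ge\frac\delta2\one_E$. In addition,
\[
e^{-\tilde\psi}\asymp\jz^{2c}(1+|\zeta|/R)^{2a+2}e^{-\psi}.
\]
Since $\varphi\le\psi+C$ on $E$, \eqref{Hor} gives a solution of $\db v=f\,\db y^k$ with
\[
\int|v|^2e^{-\tilde\psi}dA\le CR^{-2}\int_E|f|^2|\zeta|^{2c}e^{-\varphi}dA\longrightarrow0.
\]
The function $v$ is holomorphic in $B(0,\delta R)$, so the factor $|\zeta|^{2c}$ is harmless near $0$, and $v\to0$ in $L^2_\infty$. Thus $y^kf-v$ belongs to $\cA_a$. It tends to $f$ in $L^2_\infty$ by dominated convergence.

\medskip\noindent{\bf Conclusion.}
Let $a$ be large. By the second step, \eqref{growth} passes to $\cA_a$, and then to the closure of $\cA_a$ in $L^2_\infty$. This closure is therefore contained in $\cH$. By the third step it equals $\cH$, which proves (i).

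Let $K_N$ be the reproducing kernel of $\cP_N$. By \eqref{growth}, $\|K_N(\cdot,\eta)\|_N$ is locally bounded in $\eta$. Let $K_\eta\in\cH$ be a subsequential limit of $K_N(\cdot,\eta)$. For $f\in\cA_a$, with approximants $f_N$,
\[
f(\eta)=\lim\langle f_N,K_N(\cdot,\eta)\rangle_N=\langle f,K_\eta\rangle_\infty.
\]
By density, $K_\eta$ is the reproducing kernel of $\cH$ at $\eta$. Montel's theorem gives (ii).

In the same way, any subsequential limit $F'\in\cH$ of $\Pi_NF_N$ satisfies
\[
\langle F',f\rangle_\infty=\lim\langle F_N,f_N\rangle_N=\langle F,f\rangle_\infty,\qquad f\in\cA_a,
\]
so $F'=\Pi F$. Finally $\|\Pi_NF_N\|_N^2=\langle\Pi_NF_N,F_N\rangle_N\to\|\Pi F\|_\infty^2$. Thus no mass escapes to infinity, and (iii) holds.\qed

\subsection{Proof of Theorem~\ref{T1}}
We have $u_N\ge0$ and $u_N(0)=0$, and $\lap u_N$ is locally bounded uniformly in $N$. On a fixed disc, $u_N$ is therefore a bounded potential plus a harmonic function which is bounded below and bounded at the centre. Harnack's inequality and interior estimates show that $(u_N)$ is bounded in $C^{1,1/2}_{\rm loc}$.

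Suppose that $u_N\to u_0$. We apply Theorem~\ref{abs} with
\begin{equation}\label{phiN}
P_N=NP(r\zeta),\qquad\varphi_N=NQ(r\zeta)-2\Re P_N,\qquad \psi_N=\varphi_N-u_N.
\end{equation}
Here $S_N=S/r$ and $n'=N$. Conditions (A1)--(A3) follow from \eqref{EL}, \eqref{taylor} and the bound $|\rho|\le C|z|^{d-2}$ on bounded sets.

To check (A4), let $\vartheta$ be a weak-star limit point of $\one_{S_N}$. Then $\lap\psi=\vartheta\,\lap Q_0\ge0$, and $\vartheta u_0=0$ almost everywhere. The density assumption gives $\delta_0>0$ with $\int_{B(0,R)}\vartheta\,dA\ge\delta_0R^2$ for all $R$. For small $\delta$ the set $\{|\lap Q_0|<\delta\}$ has zero density at infinity. So (A4) holds with
\[
\Sigma'=\{\vartheta\ge\delta_0/2,\ |\lap Q_0|\ge\delta,\ u_0=0\}.
\]
Since $\mathbf K_{n,N}$ is the reproducing kernel of $\cP_N$, the first assertion follows.

If the tangent cone exists, every limit $u_0$ satisfies \eqref{u0}. Two solutions of \eqref{u0} differ by a harmonic function which vanishes on a set of positive area, so they coincide.\qed

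\section{Asymptotic analysis in the critical case}\label{crit}
From now on $Q$ is as in Definition~\ref{def}, so that $r^s=N^{-1/2}$. The tangent cone is $\Sigma=\C\setminus\bigcup_j\Delta_j$. The solution of \eqref{u0} equals $2(\Re w_j)^2$ in $\Delta_j$. We write
\[
\lambda=\log\Phi=G+i\theta,
\]
and we allow the H\"older exponent $\sigma$ to decrease from line to line.

\subsection{Continuation across the boundary}\label{geom}
The map $w_j$ takes the $j$-th sector to a domain bounded near $0$ by a $C^{1,\sigma}$ arc tangent to the imaginary axis. By the Kellogg--Warschawski theorem \cite[Ch.~3]{Pom}, a conformal map onto a disc has a H\"older continuous, non-vanishing derivative up to such an arc. Thus
\begin{equation}\label{kell}
\frac{d\lambda}{dw_j}=b_j+O(|z|^\sigma),\qquad b_j>0,
\end{equation}
in the closed sector. Near $0$ the function $\rho/|w_j'|^2=1+O(|z|)$ is Lipschitz. Hence $b\to b_j$, and both $b^2$ and $\log(\rho b|z|^{2-2s})$ are H\"older functions of $\Phi\in\{|\xi|=1\}$.

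Let $Y_0,Y_1$ be holomorphic in $\Omega\cup\{\infty\}$ and real at infinity, with
\[
\Re Y_0=\log(\rho b|z|^{2-2s}),\qquad \Re Y_1=b^2\qquad\text{on }\Gamma.
\]
By Privalov's theorem they are H\"older functions of $\Phi$ on $\{|\xi|\ge1\}$. In terms of them,
\begin{equation}\label{D}
D=(z/\Phi)^{s-1-c}\exp\big(\tfrac12Y_0-\tfrac14\tau_n^2Y_1\big).
\end{equation}
In $\Omega$ we put $V=\sqrt{2u}$ and $b=2G/V$. The next lemma shows that this agrees with the earlier meaning of $b$ on $\Gamma$.

\begin{lemma}\label{cont}
For small $\delta$, the functions $\Phi,\mathcal Q,Y_0,Y_1$ extend holomorphically to
\[
\Omega^+=\Omega\cup\bigcup_{z_0\in\Gamma\setminus\{0\}}B(z_0,\delta|z_0|).
\]
The functions $b$ and $V=2G/b$ extend real analytically to these discs. We have $V^2/2=Q-\Re\mathcal Q-2G$ in $\Omega^+$, and $b=|\lambda'|/\sqrt\rho$ on $\Gamma\setminus\{0\}$. Moreover:
\begin{itemize}
\item[(i)] In $B(z_0,\delta|z_0|)$ the functions $|z_0|^{-s}(\lambda-\lambda(z_0))$, $b$, $Y_0$, $Y_1$ and their derivatives with respect to $z/|z_0|$ are bounded uniformly in $z_0$.
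\item[(ii)] On bounded subsets of $\Omega^+$,
\[
|\lambda'|\asymp|z|^{s-1},\quad b\asymp1,\quad|\nabla b|\le C/|z|,\quad |G|\asymp|z|^{s-1}\operatorname{dist}(z,\Gamma).
\]
\item[(iii)] With $z=r\zeta$, the functions $\sqrt N(\lambda-\log\xi_j)$, $b$, $Y_0$, $Y_1$ converge respectively to $b_jw_j(\zeta)$, to $b_j$ and to constants. The convergence is in $C^1_{\rm loc}$ of an open sector slightly wider than $\Delta_j$.
\item[(iv)] On $\Gamma\setminus\{0\}$, the derivatives $\partial_G$ of $\log(\lambda'/z^{s-1})$, $Y_0$, $Y_1$ and $b$ are $O(|z|^{\sigma-s})$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix $z_0\in\Gamma\setminus\{0\}$ and use the variable $x=(z-z_0)/|z_0|$. Let $\tilde Q$ and $\tilde u$ denote $Q-2\Re P$ and $u$ divided by $|z_0|^{2s}$, and put $\tilde\lambda=|z_0|^{-s}(\lambda-\lambda(z_0))$. All radii and bounds below are uniform in $z_0$.

The polarization $\tilde Q(x,y)$, with $\tilde Q(x,\bar x)=\tilde Q(x)$, is holomorphic and bounded in a bidisc, and $\partial_x\partial_y\tilde Q(0,0)\asymp1$. The function $\tilde u$ is bounded in $C^{1,1/2}$, as in the proof of Theorem~\ref{T1}, and its gradient vanishes on $\Gamma$. By the implicit function theorem the equation
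\begin{equation}\label{schw}
\partial_x\tilde Q(x,y)=\partial(\tilde Q-\tilde u)(x)
\end{equation}
has a unique small solution $y=y(x)$ for $x$ in a small disc. It is continuous, holomorphic in $\Omega$, and equal to $\bar x$ on $\Gamma$.

By \eqref{kell}, the inverse map $x=F(\tilde\lambda)$ is defined on a right half-disc, with $|F'|\asymp1$. The formula $F(-\bar\omega)=\overline{y(F(\omega))}$ extends $F$ to a bounded holomorphic function on the full disc. Hence $F$ is univalent on a smaller disc, and $\tilde\lambda$ extends to a disc in the $x$-plane. The same formula now extends $y$, and \eqref{schw} extends $\partial(\tilde Q-\tilde u)$. Since $Q-u=\Re\mathcal Q+2G$ in $\Omega$, this extends $\mathcal Q$.

It follows that $\tilde u|_\Omega$ has a uniformly analytic extension. This extension vanishes with its gradient on $\{\Re\tilde\lambda=0\}$, and its Laplacian is comparable to $1$. It is therefore $(\Re\tilde\lambda)^2$ times an analytic function comparable to $1$, which extends $b$. In the coordinates $(G,\theta)$ the equation $\lap u=\rho$ reads
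\[
(\partial_G^2+\partial_\theta^2)(2G^2/b^2)=4\rho/|\lambda'|^2.
\]
Its terms of order zero and one in $G$ give
\begin{equation}\label{bG}
b^{-2}=\rho/|\lambda'|^2,\qquad\partial_G(b^{-2})=\tfrac13\partial_G(\rho/|\lambda'|^2)\qquad\text{on }\Gamma\setminus\{0\}.
\end{equation}
The boundary values of $\Re Y_0$ and $\Re Y_1$ are now uniformly analytic functions of $\tilde\lambda$. Subtracting their holomorphic extensions and reflecting, we extend $Y_0$ and $Y_1$. The extensions agree on overlapping discs when $\delta$ is small, because the $2m$ arcs have distinct directions. This proves (i), and also (ii) inside the discs.

Outside the discs, (ii) follows from \eqref{kell}, from the $C^1$ convergence $u_N\to2(\Re w_j)^2$, and from $u>0$ in $\Omega$. The same facts and the continuity of $Y_0,Y_1$ give (iii) in $\Delta_j$. Uniform analyticity carries (iii) to the wider sector.

Finally, $\log(\lambda'/z^{s-1})$, $Y_0$ and $Y_1$ are bounded in $B(z_0,\delta|z_0|)$. On the part of this disc lying in $\Omega$ they differ from constants by $O(|z_0|^\sigma)$. The two-constants theorem and Cauchy's estimate give (iv) for these three functions, with a smaller $\sigma$. For $b$ it then follows from \eqref{bG}.
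\end{proof}

\subsection{The choice of the subharmonic weight}\label{weight}
We keep $\varphi_N$ and $P_N$ as in \eqref{phiN}. The function $\psi_N$ must now carry the extra mass $n-N=\tau_n\sqrt N$. With $z=r\zeta$, put
\[
\beta_N(\zeta)=\begin{cases}
2\tau_n\sqrt NG,&z\in\Omega,\\
\max\{-1,\ 2\tau_n\sqrt NG-NV^2/2\},&z\in\Omega^+\setminus\Omega,\\
-1,&z\notin\Omega^+.
\end{cases}
\]
The function $\varphi_N-NV^2/2+2\tau_n\sqrt NG$ is harmonic for $z\in\Omega^+$. The second entry of the maximum equals $\tau_nb\sqrt NV-NV^2/2$. It vanishes on $\Gamma$. It is less than $-1$ near $\partial\Omega^+$ when $|\zeta|\ge L$, for a large fixed $L$. Hence $\varphi_N-u_N+\beta_N$ is continuous and subharmonic for $|\zeta|>L$. In this region the $\beta_N$ are locally uniformly Lipschitz and converge, by Lemma~\ref{cont}.

It follows that
\[
\psi^0_N=\varphi_N-u_N+\chi_*(\cdot/L)\beta_N\quad\text{satisfies}\quad\lap\psi_N^0\ge-C_1\one_{B(0,2L)}
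\]
for a constant $C_1$. Choose a disc $B\subset\Sigma$ with $A(B)=8C_1L^2$. We take it so far from $0$ and from $\partial\Sigma$ that $\beta_N=-1$ and $\lap\psi_N^0\ge\frac12$ on $B$ for large $N$. Put
\[
\psi_N(\zeta)=\psi_N^0(\zeta)+\int\log|\zeta-\eta|^2\big(C_1\one_{B(0,2L)}-\tfrac12\one_B\big)(\eta)\,dA(\eta).
\]
The added potential is bounded because its total mass is zero, and $\psi_N$ is subharmonic.

We have $\psi_N\le\varphi_N+C$. Indeed, $2\tau_n\sqrt NG-NV^2/2\le\tau_n^2b^2/2$ on bounded sets, while $u/G\to\infty$ at infinity. Also $S_N\subset(S/r)\cup\overline{B(0,2L)}$. Conditions (A1)--(A4) follow, with $n'=n$ and with $\Sigma'$ the far part of a sector inside $\Sigma$. The limit satisfies
\begin{equation}\label{psi}
\psi=Q_0-u_{\mathbf t}+O(1).
\end{equation}
So Theorem~\ref{abs} applies with $\cH=\cH(u_{\mathbf t})$. This proves Theorem~\ref{T2}(4).

\subsection{Model problem}
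Put $X_j=2\Re w_j-t_j$, so that $|e_j|^2W=|w_j'|^2\cN'(X_j)$. Define
\begin{equation}\label{kj}
g_j=\frac{\chi_jw_j'\,\cN(X_j)}{e_j},\qquad
k_j=\frac{\overline{\db g_j}}W=e_j\Big(\chi_j+\frac{\partial\chi_j}{w_j'}\frac{\cN(X_j)}{\cN'(X_j)}\Big).
\end{equation}
On the support of $\nabla\chi_j$ we have $X_j\le C-\delta|\zeta|^s$. Hence $k_j-\chi_je_j\in L^2_\infty$, and \eqref{dbar} applies to $F=\db(\chi_je_j)$ for every $a$.

\begin{lemma}\label{modelL}
Problem \eqref{Psi} has a unique solution. It is the unique $\Psi_j\in\cE(u_{\mathbf t})$ such that $\Psi_j-k_j$ lies in $L^2_\infty$ and is orthogonal to $\cH$. The matrix
\begin{equation}\label{M}
M_{ij}(\mathbf t)=\langle\Psi_i-k_i,\Psi_j-k_j\rangle_\infty-\langle\chi_ie_i-k_i,\chi_je_j-k_j\rangle_\infty
\end{equation}
does not depend on the cut-offs.
\end{lemma}
\begin{proof}
Solve $\db v=\db(\chi_je_j)$ by \eqref{dbar}, with $a$ large. The entire function $\chi_je_j-v$ is square integrable against $\jz^{-C}e^{-\psi}$. The gradient of $Q_0-u_{\mathbf t}$ grows polynomially, so \eqref{psi} and the mean value inequality show that $\chi_je_j-v\in\cE(u_{\mathbf t})$. Thus the solutions of the first line of \eqref{Psi} form the non-empty affine space $\chi_je_j-v+\cH$.

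By Theorem~\ref{abs}(i), the entire functions $f$ with $\zeta^af\in\cH$ are dense in $\cH$ and satisfy $|f|^2\le C\jz^{2a_0-2a}e^\psi$. On the other hand, $|g_j|^2e^\psi$ grows polynomially. For large $a$, Stokes' theorem therefore gives
\[
\int f\bar k_jW\,dA=\int\db(fg_j)\,dA=0.
\]
So the second line of \eqref{Psi} says that $\Psi_j-k_j\perp\cH$. Exactly one element of the affine space has this property.

For $\gamma\in\C^m$ put $\Psi=\sum\gamma_j\Psi_j$, $e=\sum\gamma_j\chi_je_j$ and $g=\sum\bar\gamma_jg_j$. The $\chi_j$ have disjoint supports, so $2e\,\db g-|e|^2W=\db(eg)$. Expanding the squares in \eqref{M} gives
\[
\sum\gamma_i\bar\gamma_jM_{ij}=\int\Big(|\Psi|^2W+\Re\,\db\big((e-2\Psi)g\big)\Big)dA.
\]
Changing the cut-offs leaves $\Psi$ unchanged and alters $(e-2\Psi)g$ by a rapidly decreasing function. The integral is therefore unchanged.
\end{proof}

\subsection{The outer parametrix and its dual}
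Norms and inner products without an index refer to $L^2(W_NdA)$. We write $q=q_n$ and, on $\Omega^+$,
\[
X=\sqrt NV-\tau_nb,\qquad J=|D|^2|z|^{2c}e^{\tau_n^2b^2/2}.
\]
Since $bV=2G$, completing the square gives the exact identity
\begin{equation}\label{qW}
|q|^2W_N=\sqrt N\,J\,\cN'(X).
\end{equation}
On bounded sets $J\asymp|z|^{2s-2}$, and on $\Gamma$ we have $J=\rho b=|\lambda'|^2/b$.

Choose a smooth cut-off $\chi=\chi_*(z/r)\chi_\Gamma(z)$ supported in $\Omega^+$. Here $\chi_\Gamma$ does not depend on $N$ and equals $1$ near $\overline\Omega\setminus\{0\}$. Near the origin it depends only on $\arg z$, in such a way that $\chi(r\zeta)=\sum_j\chi_j(\zeta)$ there. Then $|\nabla\chi|\le C/|z|$, and
\begin{equation}\label{supp}
X\le C-\delta\sqrt N|z|^s\qquad\text{on }\operatorname{supp}\nabla\chi\subset S\cup\overline{B(0,2r)}.
\end{equation}
The dual functions are
\begin{equation}\label{k}
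g=\frac{\chi\lambda'\cN(X)}q,\qquad
k=\frac{\overline{\db g}}{W_N}=q\Big(\chi\Theta+\frac{\overline{\lambda'}\,\partial\chi}{\sqrt NJ}\frac{\cN(X)}{\cN'(X)}\Big),\qquad
\Theta=\frac{\overline{\lambda'}\,\partial X}{\sqrt NJ}.
\end{equation}
Outside a large fixed disc we use a fixed cut-off to replace $\cN(X)$ by $1$, so that $g=\lambda'/q$ near infinity. Since $u\ge\delta$ there, the exterior of this disc contributes $O(e^{-\delta N})$ to the integrals below, and we omit this contribution.

At infinity $g\sim\kappa_n^{-1}z^{-n-1}$. By Stokes' theorem, for every polynomial $f$ of degree at most $n$,
\begin{equation}\label{dual}
\langle f,k\rangle=\int\db(fg)\,dA=\kappa_n^{-1}\cdot(\text{coefficient of $z^n$ in }f).
\end{equation}

We pass to the microscopic scale by
\[
\widehat F(\zeta)=N^{1/4}r^{1+c}e^{-NP(r\zeta)}F(r\zeta),\qquad\|\widehat F\|_N^2=\sqrt N\,\|F\|^2.
\]
It suffices to argue along subsequences on which the $\gamma_j$ converge. We use the same letters for their limits.

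\begin{lemma}\label{gap}
Locally uniformly, $\widehat{\chi q}\to\sum\gamma_j\chi_je_j$ and $\widehat k\to\sum\gamma_jk_j$. The difference $\widehat{\chi q}-\widehat k$ converges strongly.
\end{lemma}
\begin{proof}
By Lemma~\ref{cont}(iii), in the $j$-th widened sector we have
\[
X\to X_j,\qquad Nr^2J\to b_j|w_j'|^2,\qquad\Theta\to1.
\]
By \eqref{qW}, $|\widehat q/e_j|\to\sqrt{b_j}$. Since $\widehat q/e_j$ is holomorphic, it is asymptotically constant.

To find the constant, note that the logarithmic derivative in $\zeta$ of $\Phi^ne^{N\mathcal Q/2-NP}$ is
\[
\partial(\varphi_N-u_N)+(n-N)r\lambda'(r\zeta).
\]
This tends to $(t_j-w_j)w_j'$, uniformly on bounded segments of the bisector down to $\zeta=0$. Together with \eqref{D} and \eqref{gamma}, it gives $\widehat q/e_j\to\gamma_j$. Comparing \eqref{k} with \eqref{kj} now yields both local limits.

It remains to bound the tails. On $\Gamma$ we have $\overline{\lambda'}\partial V=|\lambda'|^2/b=J$. By Lemma~\ref{cont}(i) and (ii),
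\begin{equation}\label{Theta}
|\Theta-1|\le C\frac{\operatorname{dist}(z,\Gamma)}{|z|}+\frac C{\sqrt N|z|^s}\le C\frac{1+|X|}{\sqrt N|z|^s}.
\end{equation}
By \eqref{supp}, $\cN(X)/\cN'(X)$ is bounded on $\operatorname{supp}\nabla\chi$. Hence
\[
|k-\chi q|\le C|q|\,\frac{1+|X|}{\sqrt N|z|^s}.
\]
Consider the part of $\Omega^+$ where $R\le|z|\le2R$, with $r\le R\le C$. There $|V|\asymp R^{s-1}\operatorname{dist}(z,\Gamma)$, and the points within distance $x$ of $\Gamma$ occupy an area $O(Rx)$. So \eqref{qW} gives
\begin{equation}\label{dyadic}
\int_{\Omega^+\cap\{R\le|z|\le2R\}}(1+|X|)^2|q|^2W_N\,dA\le CR^s.
\end{equation}
Summing over dyadic $R\ge Lr$, we obtain for $L\ge1$
\[
\sqrt N\int_{|z|>Lr}|k-\chi q|^2W_N\,dA\le\frac C{\sqrt N}\sum_RR^{-s}\le CL^{-s}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{T2}: asymptotics for $p_n$}
By \eqref{qW} and \eqref{supp},
\[
|\db\,\widehat{\chi q}|^2e^{-\psi_N}\le Ce^{-\delta|\zeta|^{2s}}.
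\]
Fix a large $a$. By \eqref{dbar} there are solutions of $\db v_N=\db\,\widehat{\chi q}$ with $\int|v_N|^2\jz^{2a}e^{-\psi_N}dA\le C$. The functions $\widehat{\chi q}-v_N$ are entire and locally bounded. Along a subsequence, therefore, $v_N$ converges strongly to some $v$. As in the proof of Lemma~\ref{modelL}, $\sum\gamma_j\chi_je_j-v\in\cE(u_{\mathbf t})$.

By (A2), $e^{P_N}v_N=O(|\zeta|^{n-1})$ at infinity. So $\widehat{\chi q}-v_N=\widehat f$ for a polynomial $f=\kappa_nz^n+\cdots$. Put $p=\kappa_np_n$. Then $\widehat p=(I-\Pi_N)\widehat f$, while $\Pi_N\widehat k=0$ by \eqref{dual}. This gives the identity
\begin{equation}\label{key}
\widehat p-\widehat k=(I-\Pi_N)\big(\widehat{\chi q}-\widehat k-v_N\big).
\end{equation}
By Lemma~\ref{gap} and Theorem~\ref{abs}(iii), the right-hand side converges strongly, and its limit is orthogonal to $\cH$. The limit of $\widehat p$ differs from $\sum\gamma_j\chi_je_j-v$ by an element of $\cH$, so it lies in $\cE(u_{\mathbf t})$. Lemma~\ref{modelL} identifies it, and we obtain
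\begin{equation}\label{strong}
\widehat p-\widehat k\to\sum\gamma_j(\Psi_j-k_j),\qquad\widehat p-\widehat{\chi q}\to\sum\gamma_j(\Psi_j-\chi_je_j)\qquad\text{strongly.}
\end{equation}

By \eqref{dual}, the projection of $k$ onto the polynomials of degree at most $n$ is $p/\|p\|^2$. Hence
\[
\big|\,\|p\|-\|p\|^{-1}\big|\le\|p-k\|=O(N^{-1/4}).
\]
We may therefore replace $h_{n,N}^{-1/2}p_n=p/\|p\|$ by $p$ in (1)--(3).

\medskip\noindent{\bf The singular point.}
Statement (3) follows from \eqref{strong}, since $\widehat p$ is entire.

\medskip\noindent{\bf The exterior region.}
The function $F=p/q-1$ is holomorphic in $\Omega\cup\{\infty\}$. Take a large fixed $L_0$. On the band $L_0\le\sqrt NG\le2L_0$ we have $\chi=1$, and $X$ is bounded. There $|q|^2W_NdA\asymp\sqrt N\,dG\,d\theta$.

By \eqref{strong}, $\|p-\chi q\|^2=O(N^{-1/2})$. The means $\int|F|^2d\theta$ decrease as $G$ increases, so they are $O(N^{-1/2})$ at $\sqrt NG=2L_0$. Cauchy's formula in the variable $\Phi$ gives
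\begin{equation}\label{ext}
|F|^2\le\frac C{\sqrt N\min(G,1)}\qquad\text{for }\sqrt NG\ge4L_0.
\end{equation}
This proves (1).

\medskip\noindent{\bf The boundary region.}
Fix $L$, and let $|z|\ge L_Nr$ and $\sqrt N|G(z)|\le L$. For large $N$ we have $\chi=1$ on the disc of radius $\delta N^{-1/2}|z|^{1-s}$ about $z$. By \eqref{mean} and the strong convergence in \eqref{strong},
\[
|p-q|^2W_N(z)\le CN|z|^{2s-2}\int_{|z'|>L_Nr/2}|p-\chi q|^2W_N\,dA=o(\sqrt N|z|^{2s-2}).
\]
By \eqref{qW} this means that $F(z)=o(1)$. Where $\sqrt NG\ge L$, \eqref{ext} gives $F=O(L^{-1/2})$. Letting $L\to\infty$ proves (2).\qed

\section{Proof of Theorem~\ref{T3}}\label{norms}
\subsection{The norming constants}
By \eqref{dual}, $\langle p,k\rangle=1$. We also have the identity
\[
2\chi\,\db(\chi\cN(X))=\db(\chi^2\cN(X))+\chi^2\db\cN(X).
\]
Multiplying by $\lambda'$ and applying Stokes' theorem, we get
\[
2\Re\langle\chi q,k\rangle=1+\int\chi^2(\Re\Theta)\,|q|^2W_N\,dA.
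\]
Expanding the squares therefore gives
\begin{equation}\label{ident}
\|p\|^2=1+\|p-k\|^2-\|\chi q-k\|^2+I_N,\qquad I_N=\int\chi^2(1-\Re\Theta)|q|^2W_N\,dA.
\end{equation}
By \eqref{strong} and Lemma~\ref{gap},
\[
\sqrt N\big(\|p-k\|^2-\|\chi q-k\|^2\big)\to\sum\gamma_i\bar\gamma_jM_{ij}(\mathbf t).
\]

To evaluate $\sqrt NI_N$, fix a large $L$ and divide the plane into three parts.

The disc $|z|\le Lr$ contributes $o(1)$, because $\Theta\to1$ there on the support of $\chi$.

On the part where $|z|>Lr$ and $\operatorname{dist}(z,\Gamma)\ge\delta|z|$, we have $|X|\ge\delta'\sqrt N|z|^s$. By \eqref{qW} and \eqref{Theta}, this part contributes $O(L^{-s})$.

On the remaining part $\chi=1$, if $\delta$ is small. We use the coordinates $x=\sqrt NG$ and $\theta$. Since $\Re(\overline{\lambda'}\partial X)=\frac12|\lambda'|^2\partial_GX$, this part contributes
\begin{equation}\label{third}
\frac1\pi\iint\cN'(X)\Big(\sqrt N\,Y+\frac{\tau_n}2\partial_Gb\Big)dx\,d\theta,\qquad Y=\frac J{|\lambda'|^2}-\frac12\partial_GV.
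\end{equation}
The function $Y$ vanishes on $\Gamma$. By Lemma~\ref{cont}(i), the bracket in \eqref{third} equals
\[
\Big(x\,\partial_GY+\frac{\tau_n}2\partial_Gb\Big)\Big|_{G=0}+O\Big(\frac{1+x^2}{\sqrt N|z|^{2s}}\Big).
\]
Near the $j$-th corner $|z|^s\asymp|\theta-\arg\xi_j|$, so the error term contributes $O(L^{-s})$.

By Lemma~\ref{cont}(iv) and \eqref{D}, the two derivatives at $G=0$ are $O(|z|^{\sigma-s})$. This bound is integrable in $\theta$, and $\cN'(X)\le Ce^{-\delta x^2}$. So dominated convergence applies, with $X\to2x/b-\tau b$, where $b$ is now evaluated on $\Gamma$. We use
\[
\int\cN'\Big(\frac{2x}b-\tau b\Big)dx=\frac b2,\qquad\int x\,\cN'\Big(\frac{2x}b-\tau b\Big)dx=\frac{\tau b^3}4,
\]
together with $J/|\lambda'|^2=1/b$ and $\partial_G^2V=-4b^{-2}\partial_Gb$ on $\Gamma$. Letting $N\to\infty$ and then $L\to\infty$, we find that $\sqrt NI_N$ tends to
\begin{equation}\label{R}
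\mathcal R(\tau)=\frac\tau{4\pi}\int_0^{2\pi}\Big(b^2\,\partial_G\log\frac J{|\lambda'|^2}+3b\,\partial_Gb\Big)\Big|_{G=0}d\theta.
\end{equation}
Here $J$ is taken with $\tau$ in place of $\tau_n$. Since $\log J$ is affine in $\tau^2$, $\mathcal R$ is an odd polynomial of degree at most three. As $\|p\|^2=\kappa_n^2h_{n,N}$, \eqref{ident} proves \eqref{hn}.

\begin{remark}
For $Q=|z+1|^2$, \eqref{R} gives $\mathcal R(\tau)=(c+\frac12)\tau-\tau^3/6$. If $c=0$, then $\Psi_1=e_1$ and $M=0$, and \eqref{hn} agrees with Stirling's formula for $h_{n,N}=n!/N^{n+1}$. If $c=1$, the exact norming constants recalled in \cite{BLY} give $M(t)=\cN'(t)/\cN(t)$.
\end{remark}

\subsection{The partition function}
Put $a_l=\sqrt N\log(\kappa_l^2h_{l,N})$. Since \eqref{hn} holds along every sequence with $\tau_l$ convergent, the $a_l$ are bounded when $\tau_l$ is bounded. Let $F_N(x)$ be the average of $a_l$ over the integers $l$ with
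\[
0\le l-N-x\sqrt N<N^{1/4}.
\]
For fixed $x$, \eqref{hn} holds uniformly over this block with $\tau=x$. By \eqref{gamma} and \eqref{D}, within the block we have $\gamma_j(l,N)=\xi_j^l(\gamma_j'+o(1))$. Here $\gamma_j'$ does not depend on $l$, and $|\gamma_j'|^2=b_j$.

The points $\xi_j$ are distinct, because they correspond to distinct prime ends of $\Omega$. So the terms with $i\ne j$ average to zero, and
\[
F_N(x)\longrightarrow\mathcal R(x)+\sum_jb_jM_{jj}(xb_1,\dots,xb_m).
\]
Finally,
\[
\frac1{\sqrt N}\sum_{l=N}^{n-1}a_l=\int_0^\tau F_N(x)\,dx+o(1).
\]
Bounded convergence gives \eqref{Z}.\qed

\section{Proofs of Proposition~\ref{flowers} and Corollary~\ref{PIV}}\label{last}
\begin{proof}[Proof of Proposition~\ref{flowers}]
We use conformal maps of the kind that appear for harmonic perturbations of radial potentials in \cite{EM,BM}. Take distinct points $\xi_1,\dots,\xi_m$ on the unit circle, and put
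\[
f(\xi)=R\,\xi\prod_{j=1}^m(1-\xi_j/\xi)^{1/s},\qquad|\xi|>1.
\]
Then $\Re(\xi f'/f)>1-m/2s>0$, so $f$ is univalent and the complement $S$ of its image $\Omega$ is starlike.

Along the unit circle, $\arg f$ increases at the rate $1-m/2s$ and jumps by $\pi/s$ at each $\xi_j$. Thus $S$ consists of $m$ petals, separated at $0$ by sectors of opening $\pi/s$. The angles of the petals are proportional to the gaps between the $\xi_j$. A suitable choice of the $\xi_j$ therefore gives the prescribed sectors. The function $f^s$ is rational with simple zeros at the $\xi_j$, so the boundary has the required regularity. Choose $R$ so that $d\mu=s^2|z|^{2s-2}\one_S\,dA$ has mass one.

Let $\xi=f^{-1}(z)$, and define $y=\bar z^s$ on $S$ and
\[
y=R^s\xi^{-s}\prod_j(1-\bar\xi_j\xi)\qquad\text{in }\Omega.
\]
This function is continuous on $\C$. Moreover, $\db(sz^{s-1}y)=s^2|z|^{2s-2}\one_S$, and $z^{s-1}y$ grows like $z^{m-1}$. By Liouville's theorem there is a polynomial $P$ of degree $m$ with
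\[
sz^{s-1}y(z)=\int\frac{d\mu(z')}{z-z'}-P'(z).
\]
For $Q=|z|^{2s}+2\Re P$, the function $u$ in \eqref{EL} then satisfies $\partial u=sz^{s-1}(\bar z^s-y)$. It is constant on $S$, and we choose $\ell$ so that it vanishes there.

In $\Omega$ we have $|y|=|\xi|^{m-2s}|z|^s<|z|^s$, so $u$ has no critical point in $\Omega$. Since $u\to+\infty$ at infinity, it follows that $u>0$ in $\Omega$. Thus $\mu$ is the equilibrium measure, and Definition~\ref{def} is satisfied.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{PIV}]
In the symmetric case $w_j=\zeta^s$ for every $j$, and all the $t_j$ equal $t$. The space $\cH(u_{\mathbf t})$ is then invariant under rotation by $2\pi/s$. It is therefore the orthogonal sum, over $0\le l<s$, of its subspaces of functions $\zeta^lF(\zeta^s)$. We have
\[
\int|\zeta^lF(\zeta^s)|^2W\,dA=\frac1s\int|F(w)|^2|w|^{2c_l}e^{-|w|^2}dA(w).
\]
The growth condition on $F$ is the one for $s=m=1$. This gives \eqref{Ksym}.

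For the last assertion, let $K$ be the kernel of $\cH(u_{\mathbf t})$ for an arbitrary configuration of sectors. By Theorem~\ref{abs}(i), the one-point function $K(\eta,\eta)W(\eta)$ decays faster than any power along rays in the open sectors $\Delta_j$.

Now let $\eta\to\infty$ along a ray in the interior of $\Sigma$. The function $f_\eta(\zeta)=\exp(\bar\eta^s\zeta^s-|\eta|^{2s}/2)$ satisfies
\[
|f_\eta|^2e^{-Q_0}=e^{-|\zeta^s-\eta^s|^2}.
\]
Multiply it by a cut-off supported in $B(\eta,\delta|\eta|)\subset\Sigma$ and equal to $1$ on the concentric disc of half the radius. Then correct the product by \eqref{dbar}. The correction is $O(e^{-\delta'|\eta|^{2s}})$ in norm and, by \eqref{mean}, in weighted modulus at $\eta$.

We obtain $f\in\cH(u_{\mathbf t})$ with $|f(\eta)|^2e^{-Q_0(\eta)}\to1$ and $\int|f|^2W\,dA\le C|\eta|^{2c+2}$. Hence $K(\eta,\eta)W(\eta)\ge\delta|\eta|^{-2}$ along this ray. The one-point function therefore determines the sectors.
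\end{proof}

\end{document}
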